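\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\pd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\begin{center}
\Large{\textbf{
Nonlinear instability of static solutions
of the Einstein--Vlasov system
}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
We prove that strongly relativistic static solutions of the spherically symmetric
Einstein--Vlasov system are nonlinearly unstable.
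More generally, for Lipschitz profiles that are monotone in the particle energy,
linear instability implies nonlinear instability.
\end{abstract}

\section{Introduction}

This paper concerns the instability of static solutions of the asymptotically flat,
spherically symmetric Einstein--Vlasov system
\begin{align}
&\pd_t f+e^{\mu-\lambda}\frac{v}{\jv}\cdot \pd_x f
-\left(\dot\lambda\, w+e^{\mu-\lambda}\mu'\jv\right)\frac{x}{r}\cdot\pd_v f=0,
\label{vlasov}\\
&e^{-2\lambda}=1-\frac{2m}{r},\quad
\mu'=e^{2\lambda}\left(\frac{m}{r^2}+4\pi r p\right),\quad
\dot\lambda=-4\pi r e^{\lambda+\mu}j,
\label{field}
\end{align}
with $\mu(t,\infty)=0$.
Here $x$, $v\in\R^3$, $r=|x|$, $w=x\cdot v/r$, $\jv=\sqrt{1+|v|^2}$,
the dot and the prime stand for $\pd_t$ and $\pd_r$, and
$$\rho=\int \jv f\,dv,\quad p=\int\frac{w^2}{\jv}f\,dv,\quad j=\int wf\,dv,\quad
m(t,r)=\int_{|x|<r}\rho\,dx.$$
The system describes a relativistic star cluster with density $f(t,x,v)\ge 0$
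in the spacetime with metric $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2g_{S^2}$
(see the review \cite{rein}).
All functions of $(x,v)$ below are spherically symmetric, that is,
they depend only on $r$, $w$ and $L=|x\times v|^2$.
We write $\beta=w/\jv$. The equations \eqref{field} imply
\begin{equation}\label{sum}
\lambda'+\mu'=4\pi r e^{2\lambda}(\rho+p).
\end{equation}

We call an initial datum {\em regular} if it is nonnegative, belongs to $C^1_c(\R^6)$,
and satisfies $2m<r$ for $r>0$.
By Rein and Rendall \cite{RR}, a regular datum launches a unique classical solution
on a maximal interval $[0,T_{\max})$, and $T_{\max}=\infty$
if $|v|$ is bounded on $\supp f(t)$ uniformly in $t\in[0,T_{\max})$.
The solution is constant along the characteristics of \eqref{vlasov},
and the ADM mass $M(f)=\int\rho\,dx$ is conserved.

We consider static solutions of the form
\begin{equation}\label{static}
f_0=\phi(E,L),\qquad E=e^{\mu_0(r)}\jv,
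\end{equation}
where the subscript $0$ marks the quantities generated by $f_0$, and $2m_0<r$ for $r>0$.
Our assumption on the profile is the following.
\begin{description}
\item[{\rm (A)}]\
$\phi:(0,\infty)\times[0,\infty)\to[0,\infty)$ is locally Lipschitz,
is nonincreasing in $E$, and vanishes for $E\ge E_0$, where $E_0\in(0,1)$ is a constant.
\end{description}
Since $\mu_0$ increases to $0$, the set $\{E\le c\}$ is compact for every $c<1$.

The main examples are the isotropic families.
Let $\Phi:\R\to[0,\infty)$ be locally Lipschitz and nondecreasing, with
\begin{equation}\label{Phi}
\Phi(s)=0 \ \mbox{ for } s\le 0,\qquad
\Phi(s)\ge cs^k \ \mbox{ for small } s>0,
\end{equation}
where $c>0$ and $k<3/2$.
By Ramming and Rein \cite{RaR}, for each $\kappa>0$ there is a unique static solution
\begin{equation}\label{family}
f^{\kappa}=\Phi(1-E/E_0)\quad\mbox{with}\quad \log E_0-\mu_0(0)=\kappa,
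\end{equation}
and it is compactly supported, with $E_0=E_0(\kappa)\in(0,1)$.
The parameter $\kappa$ measures the central redshift.

\begin{definition}\label{def1}
A static solution $f_0$ is called {\em unstable} if there are constants $\eps_0$, $C>0$
with the following property.
For every small $\delta>0$ there is a regular datum with
$$\|f(0)-f_0\|_{L^\infty}\le\delta,\qquad \supp f(0)\subset\{E\le E_0+\delta\},$$
whose solution satisfies
$$\sup_{r>0}|m(T,r)-m_0(r)|\ge\eps_0$$
at some time $T<T_{\max}$ with $T\le C|\log\delta|$.
\end{definition}

Zel'dovich and Podurets \cite{ZP} predicted in the 1960s that clusters
with large central redshift are unstable,
and simulations support this prediction (see \cite{AR,GSR}).
The linear theory goes back to Ipser and Thorne \cite{IT} (see also \cite{KM,HR}).
Had\v{z}i\'c, Lin and Rein \cite{HLR} proved, for a class of isotropic families,
that the linearized system has a growing mode when $\kappa$ is large.
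To our knowledge, the passage to the nonlinear system has remained open (see \cite{rein}),
and no static solution of \eqref{vlasov}--\eqref{field} has been proved to be
nonlinearly unstable.

Our main result confirms the prediction for the nonlinear system.

\begin{theorem}\label{thm1}
Let $\Phi$ be as above.
Then there is $\kappa_0=\kappa_0(\Phi)$ such that the static solution $f^\kappa$
is unstable for every $\kappa>\kappa_0$.
\end{theorem}

\begin{remark}
Theorem \ref{thm1} covers the King model $\Phi(s)=(e^s-1)_+$
and the polytropes $\Phi(s)=s_+^k$ with $1\le k<3/2$.
If the profile is $C^1$, our initial data also converge to the static solution in $C^1$
(see Lemma \ref{lem:data}).
\end{remark}

\begin{remark}
A breakdown of the solution does not count as instability in Definition \ref{def1}.
The deviation occurs while the solution is classical,
and it is seen in the Hawking mass $m$ as a function of the area radius.
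In particular, $\|\rho(T)-\rho_0\|_{L^1}\ge\eps_0$.
\end{remark}

\begin{remark}
We do not determine the smallest possible $\kappa_0$,
and we do not treat profiles that fail to be Lipschitz.
Whether the perturbed cluster collapses to a black hole is not decided here.
\end{remark}

Theorem \ref{thm1} comes from a criterion that holds for all static solutions satisfying (A).
Let $\phi_E=(\pd_E\phi)(E,L)$. This is defined for almost all $(x,v)$,
because $(E,L)$ is a submersion outside the null set $\{wL=0\}$.
For $\chi\in C^1(\R^6)$ odd in $v$, we put
$$\cT\chi=e^{\mu_0-\lambda_0}\left(\frac{v}{\jv}\cdot\pd_x\chi
-\mu_0'\jv\frac{x}{r}\cdot\pd_v\chi\right),\quad
\ell(r)=4\pi r e^{\lambda_0+\mu_0}\int|\phi_E|\,w\chi\,dv,$$
and
\begin{equation}\label{def:I}
I(\chi)=\iint e^{\lambda_0}|\phi_E|\left(\cT\chi-E\beta^2\ell\right)^2dx\,dv
-\int_0^\infty e^{\mu_0-\lambda_0}(1+2r\mu_0')\,\ell^2\,dr.
\end{equation}
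This is the quadratic form of the linear theory \cite{IT,KM,HLR}.
It takes a negative value exactly when there is a growing mode
(see Remark \ref{rem:mode} below).

\begin{theorem}\label{thm2}
Let $f_0$ be a static solution \eqref{static} satisfying {\rm (A)}.
If $I(\chi)<0$ for some $\chi\in C^1(\R^6)$ odd in $v$, then $f_0$ is unstable.
\end{theorem}

The next lemma is due to Had\v{z}i\'c, Lin and Rein \cite{HLR} for their class of profiles.
We include a short proof under our assumptions, based on their idea of
using the self-similar regime near the center.

\begin{lemma}\label{lem:neg}
If $\kappa$ is large enough, the form $I$ associated with $f^\kappa$
takes a negative value.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm1}]
The profile $\phi(E,L)=\Phi(1-E/E_0)$ satisfies (A).
By Lemma \ref{lem:neg}, Theorem \ref{thm2} applies to $f^\kappa$ for all large $\kappa$.
\end{proof}

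The difficulty in Theorem \ref{thm2} is a loss of derivatives.
For the Vlasov--Poisson system, this loss was overcome by Guo and Strauss \cite{GS}
and by Lin \cite{lin}, with the help of the smoothing in the field equation.
In \eqref{vlasov}, the force depends pointwise on $p$ and $j$.
The high order approximation of Grenier \cite{gre} requires a smooth equilibrium,
whereas a profile satisfying \eqref{Phi} is never $C^2$.

We follow instead the strategy by which Ohta \cite{ohta} proved instability for
Schr\"odinger equations with a derivative in the nonlinearity,
and which goes back to \cite{SS,GSS,GR}.
One pairs the solution with an unstable direction to get a functional $A$,
computes its time derivative $P$,
and uses a conserved action $S$ to control the remaining directions.
No equation for the remainder has to be solved.
In \cite{ohta} the equilibrium minimizes $S$ under one constraint.
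Here the Hessian of $S$ may have many negative and null directions.
We control them by a finite family $b$ of additional moments,
and obtain a function of Chetaev type \cite{che},
$$W=C_1A\cdot P-C_2|b|^2-C_3\{S(f)-S(f_0)\},$$
which grows exponentially near $f_0$ once it is positive.
An interaction estimate, similar in spirit to that of Bony \cite{bony},
then shows that the solution stays classical until $W$ is of order one.

Section \ref{sect2} introduces the action and its Hessian.
Section \ref{sect3} contains the proof of Theorem \ref{thm2}:
the test functions defining $A$, $P$ and $b$ are found in Subsection \ref{sect31},
and the nonlinear argument is given in Subsection \ref{sect32}.
Lemma \ref{lem:neg} is proved in Section \ref{sect4}.

\section{Variational structure}\label{sect2}

In Sections \ref{sect2} and \ref{sect3}, $f_0$ is a fixed static solution satisfying (A).
We choose $E_0<E_1<E_2<E_3<1$ and put $\Omega=\{E\le E_3\}$.
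For small $\eps>0$, let
$$U_\eps=\{f\in C(\R^6): f\ge0,\ \supp f\subset\Omega,\ \|f-f_0\|_{L^\infty}\le\eps\}.$$
The positive constants $C$ and $c$ do not depend on $\eps$ or on $f\in U_\eps$.
For $f\in U_\eps$, the first two equations in \eqref{field} define $\lambda$ and $\mu$.
We put $a=e^{-2\lambda}$ and $\sigma=e^{\lambda+\mu}$.
By \eqref{field} and \eqref{sum},
\begin{equation}\label{close1}
|a-a_0|\le C\eps\min\{r^2,1\},\quad |a'-a_0'|\le C\eps r,\quad
|\sigma-\sigma_0|+|\sigma'-\sigma_0'|\le C\eps.
\end{equation}

We pass to the canonical momentum
$$y=v+(e^{\lambda}-1)\,w\,\frac{x}{r},\qquad q=\frac{x\cdot y}{r}=e^\lambda w,
\qquad F(x,y)=f(x,v).$$
Then $L=|x\times y|^2$ and $dy=e^\lambda dv$.
Integrals written without a differential are taken with respect to $dx\,dy$.
Suppressing the dependence on $(x,y)$, we define
$$\omega(a)=\left\{a(1+|y|^2)-a(1-a)q^2\right\}^{1/2}=e^{-\lambda}\jv,\qquad
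h=\sigma\,\omega(a)=e^\mu\jv.$$
We have $\int\omega(a)F\,dy=\rho$ and $2\int\pd_a\omega(a)F\,dy=e^{2\lambda}(\rho+p)$. Hence
\begin{equation}\label{asigma}
a(r)=1-\frac2r\int_{|x|<r}\omega(a)F,\qquad
\log\sigma(r)=-\int_{|x|>r}\frac{2}{|x|}\,\pd_a\omega(a)F.
\end{equation}
Along the characteristics of \eqref{vlasov}, $L$ is constant,
$\dot r=\pd_qh$ and $\dot q=-\pd_rh$, where $h$ is viewed as a function of $(t,r,q,L)$.
Therefore \eqref{vlasov} becomes
\begin{equation}\label{ham}
\pd_tF+\{F,h\}=0,\qquad \{F,h\}=\pd_xF\cdot\pd_yh-\pd_yF\cdot\pd_xh.
\end{equation}

Let $F_0$ and $h_0$ be obtained from $f_0$ in the same way, so that $F_0=\phi(h_0,L)$.
The changes of variables for $f$ and for $f_0$ are different,
but $f_0$ is Lipschitz, and so
\begin{equation}\label{change}
|(F-F_0)(x,y)-(f-f_0)(x,v)|\le C|a(r)-a_0(r)|.
\end{equation}
All the functions $F$ with $f\in U_\eps$ are supported in a fixed ball $B\subset\R^6$
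centered at the origin.
We write $\|\cdot\|_p$ for the norm of $L^p(B)$.
By \eqref{close1} and \eqref{change},
\begin{equation}\label{close2}
\|F-F_0\|_\infty+\|h-h_0\|_{C^1(B)}\le C\eps.
\end{equation}

Put $\omega_i=\pd_a^i\omega(a_0)$ for $i=0,1,2$. For $g\in L^2(B)$, we define
\begin{align*}
&\alpha[g](r)=-\frac{2}{r\sigma_0(r)}\int_{|x|<r}h_0\,g,\qquad
\tau[g](r)=-\int_{|x|>r}\frac{2}{|x|}\left(\omega_1g+\omega_2F_0\,\alpha[g]\right),\\
&Kg=h_0\,\tau[g]+\sigma_0\omega_1\alpha[g].
\end{align*}

\begin{lemma}\label{lem:exp}
The operator $K:L^2(B)\to L^\infty(B)$ is compact, and
\begin{equation}\label{sym}
\int\tilde g\,Kg=\int\sigma_0\left\{\omega_1\left(\alpha[g]\tilde g+\alpha[\tilde g]g\right)
+\omega_2F_0\,\alpha[g]\alpha[\tilde g]\right\}.
\end{equation}
Moreover, let $f\in U_\eps$, $g=F-F_0$ and $N(f)=M(f)-M(f_0)-\int h_0g$. Then
\begin{description}
\item[{\rm (1)}]\
$\|a-a_0\|_\infty\le C\|g\|_2$ and $\|h-h_0-Kg\|_\infty\le C\eps\|g\|_2$.
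\item[{\rm (2)}]\
$|N(f)-\frac12\int gKg|\le C\eps\|g\|_2^2$.
\item[{\rm (3)}]\
$|N(f)|\le C\left(\|g\|_2+\|m-m_0\|_\infty\right)\|m-m_0\|_\infty$.
\end{description}
\end{lemma}

\begin{proof}
The functions $r^{-1}1_{\{|x|<r\}}$ and $|x|^{-1}1_{\{|x|>r\}}$
depend continuously on $r\ge0$ in $L^2(B)$, the first one tending to $0$ as $r\to0$.
By the Arzel\`a--Ascoli theorem, $\alpha$ and $\tau$ are compact
from $L^2(B)$ to $L^\infty(B)$, and so is $K$.
Fubini's theorem gives
$$\int\tilde g\,h_0\,\tau[g]=\int\sigma_0\,\alpha[\tilde g]
\left(\omega_1g+\omega_2F_0\,\alpha[g]\right),$$
which proves \eqref{sym}.

Next, $\sigma_0'=8\pi r\sigma_0\int\omega_1F_0\,dy$ and $m-m_0=-r(a-a_0)/2$.
Integrating the derivative of $\sigma_0(m-m_0)$, we obtain the identity
\begin{equation}\label{exact}
\sigma_0(m-m_0)(r)=\int_{|x|<r}(h_0g+\mathcal R),
\end{equation}
where
$$\mathcal R=\sigma_0\{\omega(a)-\omega_0\}g
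+\sigma_0\{\omega(a)-\omega_0-\omega_1(a-a_0)\}F_0.$$

\noindent (1) \hspace{1mm}
Since $|\mathcal R|\le C\eps|a-a_0|$, \eqref{exact} gives
$\|a-a_0-\alpha[g]\|_\infty\le C\eps\|a-a_0\|_\infty$. For small $\eps$ it follows that
\begin{equation}\label{aa}
\|a-a_0\|_\infty\le C\|g\|_2,\qquad \|a-a_0-\alpha[g]\|_\infty\le C\eps\|g\|_2.
\end{equation}
Thus $\pd_a\omega(a)F-\omega_1F_0=\omega_1g+\omega_2F_0\,\alpha[g]+O(\eps\|g\|_2)$
uniformly on $B$.
By \eqref{asigma}, $\log(\sigma/\sigma_0)=\tau[g]+O(\eps\|g\|_2)$.
Expanding $h=\sigma\omega(a)$ to first order gives (1).

\noindent (2) \hspace{1mm}
Letting $r\to\infty$ in \eqref{exact}, we get $N(f)=\int\mathcal R$.
By \eqref{aa},
$$\int\mathcal R=\int\sigma_0\left\{\omega_1\alpha[g]g
+\tfrac12\omega_2F_0\,\alpha[g]^2\right\}+O(\eps\|g\|_2^2),$$
and we use \eqref{sym}.

\noindent (3) \hspace{1mm}
We have $|\mathcal R|\le C|a-a_0|(|g|+|a-a_0|)$.
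Since $1/r\in L^2(B)$, we also have $\|a-a_0\|_2\le C\|m-m_0\|_\infty$.
\end{proof}

We now add a Casimir functional to the mass, as in \cite{KM,HR}.
Let $E_*=\frac12e^{\mu_0(0)}$.
Without changing $f_0$, we redefine $\phi(E,L)=\phi(E_*,L)+E_*-E$ for $-\infty<E<E_*$.
Then $\phi$ is globally Lipschitz in $E$, uniformly for bounded $L$. Put
$$\Psi(\eta,L)=\int_\eta^\infty\phi(E,L)\,dE,\qquad
G(z,L)=\sup_{\eta\in\R}\{-\eta z-\Psi(\eta,L)\}\quad(z\ge0).$$
The function $G$ is continuous, $G(0,L)=0$,
and the supremum is attained at every $\eta$ with $\phi(\eta,L)=z$.
We define the action $S$ and the functional $D$ by
$$S(f)=M(f)+\int G(F,L),\qquad D(f)=\int\{G(F,L)+h_0F+\Psi(h_0,L)\}.$$
By \eqref{ham}, $S$ is conserved (approximate $G$ by smooth functions).
Since $D(f_0)=0$, we have
\begin{equation}\label{SDN}
S(f)-S(f_0)=D(f)+N(f).
\end{equation}
The choice $\eta=h_0-s$ in the definition of $G$ gives, for every $s\in\R$,
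\begin{equation}\label{fenchel}
G(F,L)+h_0F+\Psi(h_0,L)\ge s(F-F_0)-\int_0^s\{\phi(h_0-s',L)-\phi(h_0,L)\}\,ds',
\end{equation}
with equality if $F=\phi(h_0-s,L)$.

Let $\cH$ be the real Hilbert space of spherically symmetric functions of $(x,y)$ with
$$(u,\tilde u)=\int|\phi_E|\,u\tilde u,\qquad \|u\|^2=(u,u),$$
where $\phi_E$ is evaluated at $(h_0,L)$. This weight is bounded and supported in $B$.

\begin{lemma}\label{lem:D}
\begin{description}
\item[{\rm (1)}]\
$\|F-F_0\|_2^2+\|f-f_0\|_{L^1}^2\le CD(f)$ for $f\in U_\eps$.
\item[{\rm (2)}]\
Let $f_n\in U_{\eps_n}$, $\eps_n\to0$ and $s_n=\sqrt{2D(f_n)}>0$.
Then a subsequence of $(F_n-F_0)/s_n$ converges weakly in $L^2(B)$ to $|\phi_E|u$,
where $u\in\cH$ and $\|u\|\le1$.
\end{description}
\end{lemma}

\begin{proof}
(1) \hspace{1mm}
The right side of \eqref{fenchel} is at least $s(F-F_0)-Cs^2$.
Optimizing in $s$ gives the bound on $F-F_0$.
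The bound on $f-f_0$ follows from \eqref{change} and Lemma \ref{lem:exp} (1).

\noindent (2) \hspace{1mm}
By (1), a subsequence has a weak limit $g$. Since $G$ is continuous, $s_n\to0$.
For $\chi\in C_c^\infty$, we take $s=s_n\chi$ in \eqref{fenchel},
integrate, and divide by $s_n^2$.
Dominated convergence gives $\frac12\ge\int\chi g-\frac12\|\chi\|^2$.
Replacing $\chi$ by its multiples, we get $|\int\chi g|\le\|\chi\|$.
The Riesz representation theorem provides $u$.
\end{proof}

The Hessian of $S$ is the operator
$$Hu=u+K(|\phi_E|u),\qquad u\in\cH.$$
By Lemma \ref{lem:exp}, $H$ is self-adjoint and $H-1$ is compact.
We write $u=u_e+u_o$ for the decomposition into even and odd parts in $y$.
The operator $K$ annihilates odd functions and takes even values.
Thus $Hu_o=u_o$, and $Hu_e$ is even.

Since $\rho_0$ and $p_0$ are Lipschitz, $\nabla h_0$ is locally Lipschitz.
The Hamiltonian flow of $h_0$ preserves the measure $|\phi_E|\,dx\,dy$,
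and so it induces a strongly continuous unitary group on $\cH$.
Its generator is skew-adjoint and acts on Lipschitz functions by $\chi\mapsto\{\chi,h_0\}$.
In the variables $(x,v)$ of $f_0$, this is the operator $\cT$ of the Introduction,
and we keep that name.
The locally Lipschitz functions form a dense invariant subspace of $\dom\cT$, hence a core.
By mollification, $C_c^\infty$ is a core as well.
The reflection $y\mapsto-y$ reverses the flow,
so $\cT$ exchanges even and odd functions.

\begin{lemma}\label{lem:I}
$I(\chi)=(H\cT\chi,\cT\chi)$ for every odd $\chi\in C^1(\R^6)$.
\end{lemma}

\begin{proof}
We use the variables $(x,v)$ of $f_0$, in which $h_0=E$.
Put $u=\cT\chi$ and $g=|\phi_E|u$.
Since $(\cT(\zeta\chi),h_0)=0$ for all test functions $\zeta=\zeta(r)$, we have
$$\int_{|x|<r}h_0g=re^{\mu_0-\lambda_0}\ell(r),\qquad\mbox{that is,}\quad
\alpha[g]=-2a_0\ell,$$
for almost all $r$. Moreover,
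$\sigma_0\omega_1=E(1+\beta^2)/(2a_0)$ and
$\sigma_0\omega_2=-E(1-\beta^2)^2/(4a_0^2)$. By \eqref{sym},
$$(Hu,u)=\|u\|^2-2(u,E\beta^2\ell)
-2\int_0^\infty\ell\,(re^{\mu_0-\lambda_0}\ell)'\,dr-\int F_0E(1-\beta^2)^2\ell^2.$$
By an integration by parts and \eqref{sum}, the third term, with its sign, equals
$$-\int_0^\infty e^{\mu_0-\lambda_0}(1+2r\mu_0')\,\ell^2\,dr+\int F_0E(1+\beta^2)\,\ell^2.$$
Finally, $\pd_wf_0=-e^{\mu_0}\beta|\phi_E|$, and an integration by parts in $w$ shows that
$$\int f_0E(3\beta^2-\beta^4)\,dv=\int|\phi_E|E^2\beta^4\,dv.$$
Collecting the terms gives \eqref{def:I}.
\end{proof}

From now on, $I(\chi)$ denotes $(H\cT\chi,\cT\chi)$ for all odd $\chi\in\dom\cT$.

\section{Proof of Theorem \ref{thm2}}\label{sect3}

We assume throughout this section that $I$ takes a negative value.
Subsection \ref{sect31} is linear, and its conclusion is Lemma \ref{lem:Q}.
In Subsection \ref{sect32} we use that lemma to construct a Lyapunov functional
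for the nonlinear system.

\subsection{Unstable directions and auxiliary moments}\label{sect31}

\begin{lemma}\label{lem:psi}
There are constants $\gamma>\gamma_1>0$ and orthonormal odd functions
$\psi_1,\dots,\psi_d\in\dom\cT$, $d\ge1$, with the following properties.
\begin{description}
\item[{\rm (1)}]\
The even function $\tilde\psi_i=H\cT\psi_i$ belongs to $\dom\cT$,
and $\cT\tilde\psi_i=\gamma^2\psi_i$.
\item[{\rm (2)}]\
If $\xi\in\dom\cT$ is odd, nonzero and orthogonal to all $\psi_i$,
then $I(\xi)+\gamma_1^2\|\xi\|^2>0$.
\end{description}
\end{lemma}

\begin{proof}
Up to an error of norm at most $1/2$, the compact operator $H-1$ is a symmetric operator
of finite rank with range in $\dom\cT$.
Since $\cT$ is skew-adjoint, this gives
\begin{equation}\label{garding}
\|\cT\chi\|^2\le2I(\chi)+C\|\chi\|^2.
\end{equation}
The compactness also shows that $I$ is weakly lower semicontinuous for the graph norm.

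Let $-\gamma^2$ be the infimum of $I(\chi)$ over odd $\chi\in\dom\cT$ with $\|\chi\|=1$.
It is negative by assumption and finite by \eqref{garding}.
A minimizing sequence has a weak limit $\chi$ with $\|\chi\|\le1$ and $I(\chi)\le-\gamma^2$.
Hence $\|\chi\|=1$, and the infimum is attained.
The null space of the nonnegative form $I+\gamma^2\|\cdot\|^2$ has finite dimension.
Indeed, an infinite orthonormal sequence in it would tend weakly to $0$ for the graph norm,
which contradicts lower semicontinuity.

Let $\psi_1,\dots,\psi_d$ be an orthonormal basis of this null space. Then
$$(H\cT\psi_i,\cT\chi)=-\gamma^2(\psi_i,\chi)$$
for odd $\chi\in\dom\cT$, and both sides vanish for even $\chi$. This proves (1).
On the unit vectors orthogonal to all $\psi_i$, the infimum of $I$ is either nonnegative
or, by the argument above, attained.
In both cases it exceeds $-\gamma^2$, and (2) holds for $\gamma_1$ close to $\gamma$.
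\end{proof}

\begin{remark}\label{rem:mode}
By Lemma \ref{lem:exp} (1), the linearization of \eqref{ham}
with $F-F_0=|\phi_E|u$ is $\pd_tu=-\cT Hu$.
It has the solution $e^{\gamma t}(\gamma\psi_1-\cT\psi_1)$.
Conversely, if $e^{zt}u$ is a nonzero complex solution with $\Re z>0$,
then $u_o\ne0$ and $I(\Re u_o)+I(\Im u_o)=-z^2\|u_o\|^2$.
Hence $z$ is real and $I$ takes a negative value,
and by density it does so on a smooth function.
\end{remark}

For $u\in\cH$, we define $A(u)$, $P(u)\in\R^d$ by
$$A_i(u)=(u,\psi_i),\qquad P_i(u)=(u,\tilde\psi_i).$$
The next lemma takes the place of the constrained minimization in \cite{ohta}.

\begin{lemma}\label{lem:b}
There are finitely many even functions $\theta_k\in\dom\cT$ such that,
with $b(u)=((u,\theta_k))_k$,
\begin{description}
\item[{\rm (1)}]\
$\sum_k(u,\cT\theta_k)^2\le\|u_o\|^2$ for all $u\in\cH$.
\item[{\rm (2)}]\
$(Hu,u)+\gamma_1^2|b(u)|^2+C|P(u)|^2\ge c\|u\|^2$ for all even $u\in\cH$.
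\end{description}
\end{lemma}

\begin{proof}
Choose increasing finite dimensional spaces $V_n$ whose union is dense,
for the graph norm, in the even part of $\dom\cT$.
Take a basis of $V_n$ that is orthonormal for the norm
$(\|\cT\theta\|^2+n^{-1}\|\theta\|^2)^{1/2}$,
and let $b^n$ be the corresponding vector of moments.
Property (1) holds for each $n$ by Bessel's inequality. Moreover,
\begin{equation}\label{bn}
|(u,\theta)|\le|b^n(u)|\left(\|\cT\theta\|^2+n^{-1}\|\theta\|^2\right)^{1/2},
\qquad\theta\in V_n.
\end{equation}

Suppose that (2) fails for every $n$. Then there are even $u_n$ with $\|u_n\|=1$ and
$$(Hu_n,u_n)+\gamma_1^2|b^n(u_n)|^2+n|P(u_n)|^2\le1/n.$$
Along a subsequence, $u_n$ converges weakly to some $u$, and $|b^n(u_n)|\to b_*<\infty$.
Since $H-1$ is compact,
\begin{equation}\label{lim}
P(u)=0,\qquad 1-\|u\|^2+(Hu,u)+\gamma_1^2b_*^2\le0.
\end{equation}
By \eqref{bn}, $|(u,\theta)|\le b_*\|\cT\theta\|$ for all even $\theta\in\dom\cT$,
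and hence for all $\theta\in\dom\cT$.
As $\cT$ is skew-adjoint, it follows that $u=\cT\xi$
for an odd $\xi\in\dom\cT$ with $\|\xi\|\le b_*$.
Now $0=P_i(u)=-\gamma^2(\xi,\psi_i)$, and \eqref{lim} gives
$I(\xi)+\gamma_1^2\|\xi\|^2\le0$.
By Lemma \ref{lem:psi} (2), $\xi=0$. Then $u=0$, which contradicts \eqref{lim}.
\end{proof}

We fix $\Lambda\in(\gamma_1,\gamma)$.

\begin{lemma}\label{lem:Q}
There are finitely many functions $\chi_k\in C_c^\infty$,
a real symmetric matrix $Q$ and a function $u_*\in C_c^\infty$ such that, with
$$Z(u)=((u,\chi_k))_k,\qquad \dot Z(u)=((Hu,\cT\chi_k))_k,$$
\begin{description}
\item[{\rm (1)}]\
$2QZ(u)\cdot\{\dot Z(u)-\Lambda Z(u)\}+(Hu,u)\ge c\|u\|^2$ for all $u\in\cH$.
\item[{\rm (2)}]\
$2\Lambda\,QZ(u_*)\cdot Z(u_*)>(Hu_*,u_*)$.
\end{description}
\end{lemma}

\begin{proof}
Both properties persist, with a smaller $c$, under small changes
of $\chi_k$ in the graph norm and of $u_*$ in $\cH$.
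Since $C_c^\infty$ is a core, it suffices to find $\chi_k\in\dom\cT$ and $u_*\in\cH$.
We take the functions $\psi_i$, $\tilde\psi_i$ and $\theta_k$, so that $Z=(A,P,b)$,
and we define $Q$ by
$$QZ\cdot Z=C_1A\cdot P-\frac{\gamma_1^2}{\Lambda}|b|^2$$
with a large constant $C_1$.
By Lemma \ref{lem:psi} (1) and Lemma \ref{lem:b} (1),
we have $\dot Z=(P,\gamma^2A,\dot b)$ with $|\dot b|\le\|u_o\|$. Therefore
\begin{align*}
2QZ\cdot(\dot Z-\Lambda Z)
&=C_1\left(|P|^2+\gamma^2|A|^2-2\Lambda A\cdot P\right)
+2\gamma_1^2|b|^2-\frac{2\gamma_1^2}{\Lambda}\,b\cdot\dot b\\
&\ge C_1\left(1-\frac{\Lambda^2}{\gamma^2}\right)|P|^2
+\gamma_1^2|b|^2-\frac{\gamma_1^2}{\Lambda^2}\|u_o\|^2.
\end{align*}
The moments $P$ and $b$ depend only on $u_e$,
and $(Hu,u)=(Hu_e,u_e)+\|u_o\|^2$.
Thus (1) follows from Lemma \ref{lem:b} (2) when $C_1$ is large.

For $u_*=\gamma\psi_1-\cT\psi_1$, we have $A(u_*)\cdot P(u_*)=\gamma^3$
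and $(Hu_*,u_*)=\gamma^2+I(\psi_1)=0$.
So (2) also holds when $C_1$ is large.
\end{proof}

\subsection{Proof of nonlinear instability}\label{sect32}

For $f\in U_\eps$, we put
$$Z_f=\left(\int\chi_k(F-F_0)\right)_k,\qquad
\dot Z_f=\left(\int F\{\chi_k,h\}\right)_k,$$
and define
\begin{equation}\label{def:W}
W(f)=QZ_f\cdot Z_f-\frac1\Lambda\{S(f)-S(f_0)\}.
\end{equation}
By \eqref{SDN} and Lemmas \ref{lem:exp} and \ref{lem:D},
\begin{equation}\label{WD}
|W(f)|\le CD(f)\le C,\qquad f\in U_\eps.
\end{equation}

\begin{lemma}\label{lem:W}
If $\eps$ is small enough, then every classical solution satisfies
$$\frac{d}{dt}W(f(t))\ge2\Lambda W(f(t))+cD(f(t))$$
as long as $f(t)\in U_\eps$.
\end{lemma}

\begin{proof}
By \eqref{ham}, $\frac{d}{dt}Z_f=\dot Z_f$.
Since $S$ is conserved, \eqref{SDN} gives
$$\frac{d}{dt}W(f)-2\Lambda W(f)
=2QZ_f\cdot(\dot Z_f-\Lambda Z_f)+2D(f)+2N(f)=:\Gamma(f).$$
We show that $\Gamma\ge cD$ on $U_\eps$.
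If $D(f)=0$, then $F=F_0$ and $\Gamma(f)=0$.
So, if the claim fails, there are $f_n\in U_{\eps_n}$ with $\eps_n\to0$,
$s_n=\sqrt{2D(f_n)}>0$ and $\limsup\Gamma(f_n)/s_n^2\le0$.
By Lemma \ref{lem:D}, we may assume that $g_n=(F_n-F_0)/s_n$
converges weakly to $|\phi_E|u$ with $\|u\|\le1$.
Then, by Lemma \ref{lem:exp},
$$\frac{Z_{f_n}}{s_n}\to Z(u),\qquad
\frac{2N(f_n)}{s_n^2}\to(Hu,u)-\|u\|^2,$$
and $(h_n-h_0)/s_n\to K(|\phi_E|u)$ in $L^\infty(B)$.

We have $\int F_0\{\chi_k,h_0\}=0$ and $\{F_0,\chi_k\}=|\phi_E|\cT\chi_k$.
After an integration by parts,
$$\frac1{s_n}\int F_n\{\chi_k,h_n\}
=\int g_n\cT\chi_k+\left(\frac{h_n-h_0}{s_n},\cT\chi_k\right)
+\int g_n\{\chi_k,h_n-h_0\}.$$
The last term is $O(\eps_n)$ by \eqref{close2}.
Hence $\dot Z_{f_n}/s_n\to\dot Z(u)$.
By Lemma \ref{lem:Q} (1),
$$\lim_{n\to\infty}\frac{\Gamma(f_n)}{s_n^2}\ge c\|u\|^2+1-\|u\|^2\ge\min\{c,1\},$$
which is a contradiction.
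\end{proof}

\begin{lemma}\label{lem:data}
For small $\delta>0$ there is a regular datum $f_\delta$,
supported in $\{E\le E_0+C\delta\}$, such that
$$\|f_\delta-f_0\|_{L^\infty}\le C\delta,\qquad
|S(f_\delta)-S(f_0)|\le C\delta^2,\qquad W(f_\delta)\ge c\delta^2.$$
If the profile in {\rm (A)} is $C^1$, then $f_\delta\to f_0$ in $C^1$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $F_\delta=\phi(h_0-\delta u_*,L)$.
With $F=F_\delta$, the first equation in \eqref{asigma}
is a Volterra equation for $a$ with a bounded kernel.
By Picard iteration and Gronwall's inequality,
it has a continuous solution $a_\delta$ with $|a_\delta-a_0|\le C\delta$.
We define
$$f_\delta(x,v)=F_\delta\left(x,\,v+(a_\delta^{-1/2}-1)\,w\,x/r\right).$$
The functions $a$ and $F$ associated with $f_\delta$ are $a_\delta$ and $F_\delta$.
The statements on the support and on the $L^\infty$ norm follow.

As $\delta\to0$, $(F_\delta-F_0)/\delta\to|\phi_E|u_*$ boundedly and almost everywhere.
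The equality case of \eqref{fenchel} gives $D(f_\delta)/\delta^2\to\frac12\|u_*\|^2$.
By \eqref{SDN} and Lemma \ref{lem:exp} (2),
$$\frac{S(f_\delta)-S(f_0)}{\delta^2}\to\frac12(Hu_*,u_*),\qquad
\frac{W(f_\delta)}{\delta^2}\to QZ(u_*)\cdot Z(u_*)-\frac{(Hu_*,u_*)}{2\Lambda}.$$
The last limit is positive by Lemma \ref{lem:Q} (2).

If the profile is $C^1$, then $F_\delta\to F_0$ in $C^1$.
The changes of variables also converge in $C^1$, by \eqref{close1}.
Thus $f_\delta$ is regular and tends to $f_0$ in $C^1$.
In general, we replace $f_\delta$ by a sufficiently fine mollification.
This preserves the estimates, because $S$ and $W$ are continuous on $U_\eps$
for uniform convergence.
\end{proof}

Lemma \ref{lem:W} requires smallness in $L^\infty$, but it controls only $D$.
The next lemma closes this gap. We write $n(t)=\|f(t)-f_0\|_{L^\infty}$.

\begin{lemma}\label{lem:sup}
Let $\eps$ be small enough.
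Let $f$ be a classical solution on $[0,T]$ with $\supp f(0)\subset\{E\le E_1\}$ and
\begin{equation}\label{boot}
n(t)+\int_0^tn(s)\,ds\le\eps
\end{equation}
for $t\in[0,T]$. Then $f(t)\in U_\eps$ on $[0,T]$.
Moreover, for every $\eta>0$ there is $C_\eta$, independent of $f$ and $T$, such that
$$n(t)\le\eta\int_0^tn(s)\,ds+C_\eta\left(n(0)+\int_0^t\sqrt{D(f(s))}\,ds\right),
\qquad t\in[0,T].$$
\end{lemma}

\begin{proof}
We work in the variables $(x,v)$. Write \eqref{vlasov} as $\cX f=0$, and put
$$g=|f-f_0|,\qquad l(t)=\|g(t)\|_{L^1},\qquad
k(t,r)=r\int g\,dv+\frac{|m-m_0|}{r^2}.$$
A direct computation gives $\cX L=0$ and
$$\cX E=-e^{\mu_0}\left\{e^{\mu-\lambda}(\mu'-\mu_0')\,w+\dot\lambda\,w^2/\jv\right\}.$$
As long as $f(t)\in U_\eps$, it follows from \eqref{field} and $j_0=0$ that
\begin{equation}\label{XE}
|\cX E|+|\cX g|\le Ck\le Cn\quad\mbox{on }\Omega,\qquad
\iint_\Omega k\,dx\,dv\le Cl.
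\end{equation}
By \eqref{boot}, for small $\eps$, a characteristic that meets $\{E\le E_1\}$
stays in $\{E\le E_2\}$ during this time.
In particular, $\supp f(t)\subset\{E\le E_2\}$,
and a continuity argument gives $f(t)\in U_\eps$ on $[0,T]$.
On all other characteristics, $g$ vanishes identically.

The flow of $\cX$ preserves the measure $e^\lambda dx\,dv$.
Hence \eqref{XE} implies
\begin{equation}\label{l1}
l(t)\le C\,\mathcal I(t),\qquad \mathcal I(t):=n(0)+\int_0^tl(s)\,ds.
\end{equation}

Fix a characteristic that meets $\{E\le E_1\}$,
and let $\bar r(t)$ and $\bar\beta(t)$ be the values of $r$ and $\beta$ along it.
We estimate $\int_0^tk(s,\bar r(s))\,ds$ by means of
$$J(t)=\iint_{|x|>\bar r(t)}e^\lambda\,g\,
\left(r\beta-\bar r(t)\bar\beta(t)\right)dx\,dv.$$
The function $r\beta=x\cdot v/\jv$ is smooth,
and both $r\beta$ and $\cX(r\beta)$ are bounded on $\Omega$.
Thus $|J|\le Cl$.
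The functions $g$ and $\bar r$ are Lipschitz, so $J$ is Lipschitz
and we may differentiate it by the transport formula.
By \eqref{XE}, the interior term is $O(l)$.
On the sphere $|x|=\bar r$, the radial velocity of a particle relative to the sphere is
$e^{\mu-\lambda}(\beta-\bar\beta)$. So, for almost all $t$,
$$\frac{dJ}{dt}=4\pi e^{\mu(t,\bar r)}\,\Pi(t)+O(l(t)),\qquad
\Pi(t):=\bar r^{\,3}\int g\,(\beta-\bar\beta)^2\,dv\,\Big|_{|x|=\bar r},$$
where $\Pi=0$ if $\bar r=0$. Together with \eqref{l1}, this gives
\begin{equation}\label{flux}
\int_0^t\Pi(s)\,ds\le C\,\mathcal I(t).
\end{equation}

Let $0<\eta<1$. If $\bar r\le\eta$, then $k(t,\bar r)\le C\eta\,n(t)$.
If $\bar r>\eta$, then $|m-m_0|/\bar r^{\,2}\le C\eta^{-2}l(t)$.
Moreover, $\pd_w\beta\ge c$ on $\Omega$,
so the velocities in $\Omega$ with $|\beta-\bar\beta|\le\eta$
form a set of measure at most $C\eta$. In both cases we obtain
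$$k(t,\bar r(t))\le C\eta\,n(t)+C\eta^{-2}l(t)+\eta^{-4}\Pi(t).$$
Along the characteristic, $f$ and $L$ are constant and $|\frac{d}{dt}E|\le Ck$.
Since $\phi$ is Lipschitz, \eqref{flux} shows that the value of $g$ on it
at time $t$ is at most
$$n(0)+C\int_0^tk(s,\bar r(s))\,ds\le C\eta\int_0^tn(s)\,ds+C\eta^{-4}\mathcal I(t).$$
It remains to take the supremum over the characteristics, rename $\eta$,
and use Lemma \ref{lem:D} (1).
\end{proof}

The three lemmas of this subsection now yield the instability.

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\eps>0$ for which Lemmas \ref{lem:W} and \ref{lem:sup} hold.
For small $\delta$, let $f$ be the solution with the datum $f_\delta$ of Lemma \ref{lem:data}.
We write $W(t)$ and $D(t)$ for $W(f(t))$ and $D(f(t))$.
Let $T>0$ be the supremum of the times $t<T_{\max}$
such that \eqref{boot} holds on $[0,t]$.
By Lemmas \ref{lem:W} and \ref{lem:sup}, for $0\le s\le t<T$ we have $f(t)\in U_\eps$ and
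\begin{equation}\label{grow}
W(t)\ge e^{2\Lambda(t-s)}W(s)+c\int_s^te^{2\Lambda(t-s')}D(s')\,ds'.
\end{equation}
Since $W(0)\ge c\delta^2$, \eqref{WD} gives $T\le\Lambda^{-1}|\log\delta|+C$.
The support of $f(t)$ stays in the compact set $\Omega$ on $[0,T)$,
so $T<T_{\max}$ by the continuation criterion. Consequently,
\begin{equation}\label{exit}
n(T)+\int_0^Tn(s)\,ds=\eps,
\end{equation}
and \eqref{grow} extends to $t=T$.

By Lemma \ref{lem:data}, \eqref{grow} and the Cauchy--Schwarz inequality,
for $t\in[0,T]$ we have
$$n(0)+\int_0^t\sqrt{D(s)}\,ds\le C\sqrt{W(t)},\qquad
\int_0^t\sqrt{W(s)}\,ds\le\frac1\Lambda\sqrt{W(t)}.$$
Let $\Theta$ be the maximum of $n/\sqrt W$ on $[0,T]$.
Lemma \ref{lem:sup} with $\eta=\Lambda/2$ gives $\Theta\le\Theta/2+C$.
Thus $\Theta$ is bounded independently of $\delta$,
and \eqref{exit} and \eqref{WD} yield
$$\eps^2\le CW(T)\le CD(T).$$
On the other hand, by \eqref{SDN}, the conservation of $S$,
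Lemma \ref{lem:exp} (3) and Lemma \ref{lem:D} (1),
$$D(T)\le C\delta^2+C\left(\sqrt{D(T)}+\|m(T)-m_0\|_\infty\right)\|m(T)-m_0\|_\infty.$$
Hence $\eps^2\le C\delta^2+C\|m(T)-m_0\|_\infty^2$,
and so $\|m(T)-m_0\|_\infty\ge c\eps$ for all small $\delta$.
After replacing $\delta$ by a fixed multiple of it,
this is the property in Definition \ref{def1}.
\end{proof}

\section{Proof of Lemma \ref{lem:neg}}\label{sect4}

In this section $f_0=f^\kappa$. We put $Y=\log E_0-\mu_0$, so that $Y(0)=\kappa$ and
$f_0=\Phi(1-e^{-Y}\jv)$.
Then $\rho_0$ and $p_0$ are functions of $Y$ alone.
Where $Y>0$, we define a rotation invariant measure in $v$ by
$$d\nu=e^{-\mu_0}\rho_0^{-1}|\phi_E|E^2\,dv
=\rho_0^{-1}e^{-Y}\jv^2\,\Phi'(1-e^{-Y}\jv)\,dv.$$
We substitute $z=e^{-Y}\jv$ and let $Y\to\infty$. By dominated convergence,
\begin{equation}\label{ultra}
e^{-4Y}\rho_0\to c_\Phi,\quad e^{-4Y}p_0\to\frac{c_\Phi}{3},\quad
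\nu(\R^3)\to\frac{4\pi}{c_\Phi}\int_0^1\Phi'(1-z)z^4\,dz=4,
\end{equation}
where $c_\Phi=4\pi\int_0^1\Phi(1-z)z^3\,dz$. In the same way, $\int\jv^{-2}d\nu\to0$.

\begin{lemma}\label{lem:ss}
Let $r_*=Re^{-2\kappa}$ and $r=r_*s$.
If first $\kappa\to\infty$ and then $R\to\infty$, we have $Y\to\infty$ and
$$\frac{m_0}{r}\to\frac3{14},\quad 4\pi r^2\rho_0\to\frac3{14},\quad
r\mu_0'\to\frac12,\quad r\lambda_0'\to0,\quad
\frac{\sigma_0(r)}{\sigma_0(r_*)}\to s^{1/2},$$
locally uniformly for $s\in(0,\infty)$.
\end{lemma}

\begin{proof}
Consider the regular solution of
\begin{equation}\label{tov}
\bar Y'=-\frac{\bar m+4\pi r^3\bar\rho/3}{r(r-2\bar m)},\quad
\bar m'=4\pi r^2\bar\rho,\quad \bar\rho=c_\Phi e^{4\bar Y},\quad
\bar Y(0)=\bar m(0)=0.
\end{equation}
Put $X_1=\bar m/r$, $X_2=4\pi r^2\bar\rho$ and $X_*=3/14$. Then
$$rX_1'=X_2-X_1,\qquad
rX_2'=-X_2\,\frac{8(X_1-X_*)+\frac43(X_2-X_*)}{1-2X_1}.$$
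The function
$$V=X_2-X_*\log X_2+8\int_{X_*}^{X_1}\frac{z-X_*}{1-2z}\,dz$$
has compact sublevel sets in $\{X_1<1/2,\ X_2>0\}$, and
$$rV'=-\frac{8(X_1-X_*)^2+\frac43(X_2-X_*)^2}{1-2X_1}.$$
Hence the solution exists for all $r>0$, and $X_1$, $X_2\to3/14$ as $r\to\infty$.

The functions $Y(e^{-2\kappa}r)-\kappa\le0$ and $e^{2\kappa}m_0(e^{-2\kappa}r)$
solve \eqref{tov} with $\bar\rho$ and $\bar\rho/3$ replaced by
$e^{-4\kappa}\rho_0$ and $e^{-4\kappa}p_0$.
As functions of $Y-\kappa\le0$, these are uniformly bounded,
and by \eqref{ultra} they converge locally uniformly to the nonlinearities in \eqref{tov}.
On a small interval $[0,r_1]$, the rescaled solutions converge to $(\bar Y,\bar m)$
by the Arzel\`a--Ascoli theorem and uniqueness for \eqref{tov}.
By continuous dependence, they then converge on every bounded interval.
This gives $Y\to\infty$ and the first two limits.
The others follow from
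$$r\mu_0'=\frac{m_0/r+4\pi r^2p_0}{1-2m_0/r},\qquad
r\lambda_0'=\frac{4\pi r^2\rho_0-m_0/r}{1-2m_0/r},$$
and from $\sigma_0'/\sigma_0=\lambda_0'+\mu_0'$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:neg}]
Let $\chi=e^{\lambda_0}\xi(r)\,w$ with $\xi\in C_c^\infty(0,\infty)$.
An integration by parts gives $e^{\mu_0}\int|\phi_E|w^2\,dv=\rho_0+p_0$.
By \eqref{sum}, $\ell=(\lambda_0'+\mu_0')\xi$. Therefore
$$\cT\chi-E\beta^2\ell=E\,\Xi,\qquad
\Xi=(\xi'-\mu_0'\xi)\beta^2+\frac{\xi}{r}\left(1-\jv^{-2}-\beta^2\right)-\mu_0'\xi,$$
and
$$I(\chi)=\int_0^\infty\sigma_0\left\{4\pi r^2\rho_0\int\Xi^2\,d\nu
-a_0(1+2r\mu_0')(\lambda_0'+\mu_0')^2\xi^2\right\}dr.$$

We take $\xi(r)=r_*\zeta(r/r_*)$ with a fixed $\zeta\in C_c^\infty(0,\infty)$,
and pass to the limit as in Lemma \ref{lem:ss}.
By \eqref{ultra} and the sentence after it, the distribution of $\beta$ under $\nu/4$
tends to the uniform probability distribution on $[-1,1]$.
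The limiting expression for $\Xi$ is $\zeta'\beta^2+(1-3\beta^2)\zeta/(2s)$. Hence
\begin{align*}
\frac{I(\chi)}{r_*\sigma_0(r_*)}
&\to\int_0^\infty s^{1/2}\left\{\frac67\left(\frac{\zeta'^2}{5}
-\frac{4\zeta\zeta'}{15s}+\frac{\zeta^2}{5s^2}\right)-\frac{2\zeta^2}{7s^2}\right\}ds\\
&=\frac6{35}\int_0^\infty\left(s^{1/2}\zeta'^2-s^{-3/2}\zeta^2\right)ds.
\end{align*}
For $\zeta(s)=s^{1/4}\zeta_1(\log s)$, the last integral equals
$$\int_\R\left(\zeta_1'(z)^2-\frac{15}{16}\zeta_1(z)^2\right)dz,$$
which is negative for a slowly varying cutoff function $\zeta_1$.
We fix such a $\zeta_1$, and then a sufficiently large $R$.
With these choices, $I(\chi)<0$ for all large $\kappa$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR}H.~Andr\'easson and G.~Rein,
{\em A numerical investigation of the stability of steady states and critical phenomena
for the spherically symmetric Einstein--Vlasov system},
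{Classical Quantum Gravity}
{\bf 23} (2006), 3659--3677.

\bibitem{bony}J.-M.~Bony,
{\em Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann,
en dimension 1 d'espace},
{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1987), Exp.~XVI.

\bibitem{che}N.~G.~Chetaev,
{\em The Stability of Motion},
Pergamon Press, 1961.

\bibitem{GR}J.~M.~Gon\c{c}alves Ribeiro,
{\em Instability of symmetric stationary states for some nonlinear Schr\"odinger equations
with an external magnetic field},
{Ann. Inst. H. Poincar\'e, Phys. Th\'eor.}
{\bf 54} (1991), 403--433.

\bibitem{gre}E.~Grenier,
{\em On the nonlinear instability of Euler and Prandtl equations},
{Comm. Pure Appl. Math.}
{\bf 53} (2000), 1067--1091.

\bibitem{GSS}M.~Grillakis, J.~Shatah and W.~Strauss,
{\em Stability theory of solitary waves in the presence of symmetry, I},
{J. Funct. Anal.}
{\bf 74} (1987), 160--197.

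\bibitem{GSR}S.~G\"unther, C.~Straub and G.~Rein,
{\em Collisionless equilibria in general relativity:
stable configurations beyond the first binding energy maximum},
{Astrophys. J.}
{\bf 918} (2021), 48.

\bibitem{GS}Y.~Guo and W.~Strauss,
{\em Instability of periodic BGK equilibria},
{Comm. Pure Appl. Math.}
{\bf 48} (1995), 861--894.

\bibitem{HLR}M.~Had\v{z}i\'c, Z.~Lin and G.~Rein,
{\em Stability and instability of self-gravitating relativistic matter distributions},
{Arch. Ration. Mech. Anal.}
{\bf 241} (2021), 1--89.

\bibitem{HR}M.~Had\v{z}i\'c and G.~Rein,
{\em Stability for the spherically symmetric Einstein--Vlasov system: a coercivity estimate},
{Math. Proc. Cambridge Philos. Soc.}
{\bf 155} (2013), 529--556.

\bibitem{IT}J.~R.~Ipser and K.~S.~Thorne,
{\em Relativistic, spherically symmetric star clusters. I.
Stability theory for radial perturbations},
{Astrophys. J.}
{\bf 154} (1968), 251--270.

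\bibitem{KM}H.~E.~Kandrup and P.~J.~Morrison,
{\em Hamiltonian structure of the Vlasov--Einstein system and the problem of stability
for spherical relativistic star clusters},
{Ann. Physics}
{\bf 225} (1993), 114--166.

\bibitem{lin}Z.~Lin,
{\em Nonlinear instability of periodic BGK waves for Vlasov--Poisson system},
{Comm. Pure Appl. Math.}
{\bf 58} (2005), 505--528.

\bibitem{ohta}M.~Ohta,
{\em Instability of solitary waves for nonlinear Schr\"odinger equations of derivative type},
{SUT J. Math.}
{\bf 50} (2014), 399--415.

\bibitem{RaR}T.~Ramming and G.~Rein,
{\em Spherically symmetric equilibria for self-gravitating kinetic or fluid models
in the nonrelativistic and relativistic case: a simple proof for finite extension},
{SIAM J. Math. Anal.}
{\bf 45} (2013), 900--914.

\bibitem{rein}G.~Rein,
{\em Stability and instability results for equilibria of a (relativistic)
self-gravitating collisionless gas: a review},
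{Classical Quantum Gravity}
{\bf 40} (2023), 193001.

\bibitem{RR}G.~Rein and A.~D.~Rendall,
{\em Global existence of solutions of the spherically symmetric Vlasov--Einstein system
with small initial data},
{Comm. Math. Phys.}
{\bf 150} (1992), 561--583; erratum, {\bf 176} (1996), 475--478.

\bibitem{SS}J.~Shatah and W.~Strauss,
{\em Instability of nonlinear bound states},
{Comm. Math. Phys.}
{\bf 100} (1985), 173--190.

\bibitem{ZP}Ya.~B.~Zel'dovich and M.~A.~Podurets,
{\em The evolution of a system of gravitationally interacting point masses},
{Soviet Astronomy}
{\bf 9} (1966), 742--749.

\end{thebibliography}
\end{document}
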